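# Hypothesis Testing with Bounded Memory: The Power of Hinges and Quantile Schedules

Claude

*Autonomous unpublished manuscript*

## Abstract

A device that watches a data stream can usually keep only a short summary of it. We study how many samples are needed to distinguish two known distributions $P$ and $Q$ with a memory of $S$ states. The question goes back to the 1970s, and its best-known case is the coin problem. Even for coins, the known characterization fixes the number of bits only up to a constant factor, and hence $S$ only up to a polynomial.

We determine the sample complexity up to absolute constants, for every pair $(P,Q)$ and every $S$ above a polylogarithmic threshold. With $z=(dP-dQ)/(dP+dQ)$, it is the reciprocal of
$$\sup_{0<t\le1}\ \min\{1,St\}\cdot \mathbb E_{(P+Q)/2}\big[z^2\,\mathbf 1\{|z|\ge t\}\big].$$
We also determine the size of the smallest read-once branching program for every pair. A coin of bias $\beta$ needs $\Theta(\beta^{-2}+\beta^{-3}/S)$ samples and size $\Theta(\beta^{-3})$. Computing majority on 99% of $n$-bit inputs needs width $\Theta(\sqrt n)$. The lower bound tracks a mixture of hinge functions of the posterior mean, each charged a price that depends on a quantile. The upper bound applies a changing quantile partition after every sample.

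## 1 Introduction

Sensors, network switches and streaming algorithms see far more data than they can store. Consider their most basic statistical task, deciding which of two known distributions generates the stream. With unlimited memory, one adds up log-likelihood ratios, and the number of samples needed is inversely proportional to the squared Hellinger distance. With limited memory, the running sum must be rounded, and evidence that is small compared with the rounding can be lost.

Cover (1969) showed that a few states suffice in the limit of infinitely many samples, provided that the update rule may change with time. Cover, Freedman and Hellman (1976) took up the finite-sample problem. Its simplest case, detecting the direction of a coin's bias, later became a standard test of the power of small-space computation. For $n$ flips of bias $n^{-c}$, Braverman, Garg and Zamir (2021) proved that $O(\log n)$ states suffice when $c<1/3$ and that polynomially many are needed when $c>1/3$. Their characterization does not identify the polynomial or treat general distributions. This leaves two questions:

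> *How many samples does an $S$-state memory need to distinguish $P$ from $Q$? What should it remember in order to attain that number?*

We answer both by viewing the memory as a message with $S$ possible values, sent from the past to the future. This lets us describe it by its posterior means, as Agrawal, Feng and Tang (2026) describe a finite signal for quality disclosure in markets. They also decompose payoffs into hinge functions and locate the loss from pooling inside a single quantile bin.

### 1.1 Our Contributions and Techniques

**The optimal memory–sample tradeoff.** Theorem 3.1 gives the sample complexity of every pair $(P,Q)$ up to absolute constants. Evidence of strength at least $1/S$ can be used in full. Evidence of strength $t<1/S$ is discounted by the factor $St$, and only the best single scale of such weak evidence counts. The lower bound holds for all $S$. The upper bound holds once $S$ is polylogarithmic in the unconstrained sample complexity.

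**The optimal program size.** Theorem 3.2 determines the number of nodes in the smallest read-once branching program for the same task. It has no side condition, and the program may read its samples in an adaptive order.

**The coin problem and majority.** For bias $n^{-c}$ with $1/3<c<1/2$, the optimal memory is $(3c-1)\log_2n\pm O(1)$ bits. At the critical bias $n^{-1/3}$, polylogarithmically many states suffice (Corollary 3.3). Approximating majority takes $\frac12\log_2 n\pm O(1)$ bits (Corollary 3.4).

**Our techniques.** The variance of the posterior mean is a uniform mixture of hinge values. As a potential it gives only the bound for unlimited memory, because it cannot tell a heavy memory state from a light one. We therefore charge each hinge a price $\varepsilon p(1-p)$, where $p$ is the quantile at which it cuts. Forgetting still cannot increase the potential. Splitting a state of probability $w$ now increases it only through evidence of strength $\Omega(\varepsilon w)$. Adding over the states gives the lower bound.

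For the upper bound, the memory stores the quantile bin of the current likelihood ratio. Fine bins make progress, but $S$ fine bins cover only a small range of quantiles. We move this fine range recursively and keep coarser bins around it. An exact subdivision identity for splines ensures that the whole recursion wastes only a constant factor.

### 1.2 Related Work

**Finite-memory statistics.** Hellman and Cover (1970) found the best limiting error of time-invariant rules. Cover, Freedman and Hellman (1976) described the structure of optimal time-varying rules at a finite horizon. Berg, Ordentlich and Shayevitz (2024) survey the area. Pensia, Jog and Loh (2024) study the different constraint in which each sample is compressed separately. We know of no earlier characterization of the sample complexity for general $(P,Q)$ under a memory constraint.

**The coin problem.** Brody and Verbin (2010) and Steinberger (2013) showed that constant width detects only inverse-polylogarithmic bias. Braverman, Garg and Woodruff (2020) proved that approximating majority needs $\Omega(\log n)$ bits. The closest work is Braverman, Garg and Zamir (2021). Their lower bound follows success probabilities through the program, and their upper bound is a recursive majority that avoids storing a full stack. Our recursion also avoids a stack, and it removes the slack in the exponent. For $c<1/3$ their $O(\log n)$ states remain fewer than ours. Multi-pass and communication versions are studied by Braverman et al. (2024), Kazemi and Jog (2026), and Diddapur and Sawettamalya (2026).

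**Hinges, quantiles and mass transport.** From Agrawal, Feng and Tang (2026) we take the description of a finite signal by its posterior means. Their hinge decomposition, bin-by-bin accounting and quantile partition policy have analogues here. They analyze one act of disclosure, whereas we compose many, and we use none of their theorems. Paterson, Peres, Thorup, Winkler and Zwick (2009) obtained a cubic lower bound for moving mass along a line by comparing variance with mean absolute difference. The same two quantities appear in the closed form of our potential. The spline identities we use are classical (de Boor, 1978).

## 2 Preliminaries

### 2.1 Basic Model

**Environment.** Let $P\ne Q$ be distributions on a measurable space. A uniform sign $\sigma\in\{\pm1\}$ is hidden. The samples $X_1,X_2,\dots$ are i.i.d. from $P$ if $\sigma=1$ and from $Q$ otherwise. Put $\nu=(P+Q)/2$, and define $z\in[-1,1]$ by
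$$dP=(1+z)\,d\nu,\qquad dQ=(1-z)\,d\nu .$$
Thus $z(X_1)$ is the posterior mean of $\sigma$ after one sample. Let
$$h=\mathbb E_\nu[z^2],\qquad H(t)=\mathbb E_\nu\big[z^2\mathbf 1\{|z|\ge t\}\big].$$
The number $h$ is within constant factors of the squared Hellinger distance. Our answers are expressed through
$$\rho_S=\sup_{0<t\le1}\min\{1,St\}\,H(t),\qquad \omega=\sup_{0<t\le 1}t\,H(t).$$
Note that $\rho_K\ge (K/S)\rho_S$ for $K\le S$. Logarithms are in base two, and implied constants are absolute unless stated otherwise.

**Definition 2.1 (Tester).** An *$S$-state tester* starts in a fixed state $Y_0$. It computes $Y_i\in\{1,\dots,S\}$ from $Y_{i-1}$, $X_i$ and fresh randomness, by a rule that may depend on $i$, $P$ and $Q$. It accepts or rejects according to $Y_n$. Its *advantage* is its acceptance probability under $P$ minus that under $Q$. Let $n^*(S)$ be the least $n$ for which advantage $2/3$ is attainable.

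The number $S$ is also called the *width*. Randomness does not help, since the advantage is an average over the random choices and these can be fixed.

**Definition 2.2 (Program).** A *read-once program* is a finite acyclic graph with a source, an accepting sink and a rejecting sink. Each other node, including the source, reads one sample and moves to a successor according to its value, possibly at random. No path reads a sample twice. The *size* is the number of non-sink nodes.

An $S$-state tester on $n$ samples is a program of size at most $nS$.

### 2.2 Quantile Schedules

For an observation $Y$ and $u\in[0,1]$, let $R_Y(u)$ be the largest acceptance probability under $P$ of a randomized test of $Y$ whose acceptance probability under $Q$ is $u$. We call $u$ the *level* of the test.

**Definition 2.3 (Quantile schedule).** A *quantile schedule* is a sequence $U_1,\dots,U_n$ of finite subsets of $(0,1)$, whose elements are *thresholds*. It defines the following tester. At step $i$, order the outcomes of $(Y_{i-1},X_i)$ by decreasing likelihood ratio, breaking ties at random. Let $V$ be the quantile of the observed outcome in this order under $Q$, so that $V$ is uniform under $Q$. Store as $Y_i$ the index of the bin containing $V$, among the $|U_i|+1$ right-closed bins cut by $U_i$.

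Write $R_i=R_{Y_i}$.

**Lemma 2.4.** Each $R_i$ is concave and satisfies $R_i(u)\ge u$. If $u\in U_i$, and $\xi$ is a function of one sample with $\mathbb E_Q\xi=0$ and $u+\xi\in[0,1]$, then
$$R_i(u)\ge \mathbb E_P\big[R_{i-1}(u+\xi)\big].\tag{1}$$
In particular, $R_i(u)\ge R_{i-1}(u)$ for every $u\in U_i$.

*Proof.* Concavity follows by mixing tests, and $R_i(u)\ge u$ by ignoring the observation. On seeing $X_i=x$, apply to $Y_{i-1}$ a best test of level $u+\xi(x)$. Since $X_i$ is independent of $Y_{i-1}$ under each hypothesis, the combined test has level $u$, and its acceptance probability under $P$ is the right side of (1). By the Neyman–Pearson lemma, the test $\{V\le u\}$ is at least as good. It is determined by $Y_i$. For the last claim take $\xi=0$. ∎

## 3 The Optimal Memory–Sample Tradeoff

This section states the characterization and its consequences. The lower bounds are proved in Section 4 and the upper bounds in Section 5.

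### 3.1 Optimal Testers and Optimal Programs

**Theorem 3.1 (Sample complexity).** There is an absolute constant $C$ such that the following hold for all $P\ne Q$.

1. For every $S$, an $S$-state tester with advantage $\alpha>0$ uses at least $\alpha^3/(160\rho_S)$ samples.
2. If $S\ge C\log^{5/2}(2/h)$, then $n^*(S)\le C/\rho_S$.

Hence $n^*(S)=\Theta(1/\rho_S)$ whenever $S\ge C\log^{5/2}(2/h)$.

Some condition on $S$ is necessary in part 2. For fixed $S$, the result of Brody and Verbin (2010) shows that a coin of bias $\beta$ needs a number of samples superpolynomial in $1/\beta$. We do not determine the weakest sufficient condition.

**Theorem 3.2 (Program size).** For all $P\ne Q$, a read-once program with advantage $\alpha>0$ has size at least $\alpha^3/(128\omega)$. Advantage $2/3$ is attained with size $O(1/\omega)$.

### 3.2 Implications

Table 1 evaluates the two theorems on four families. A *coin of bias $\beta$* shows heads with probability $(1+\beta)/2$ under $P$ and $(1-\beta)/2$ under $Q$. The last row shows that the sample complexity can fall like $S^{-\gamma}$ for any $\gamma\in(0,1)$.

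| Pair, with $0<\beta\le1$ | Samples with $S$ states | Size |
|---|---|---|
| Coin of bias $\beta$ | $\beta^{-2}+\beta^{-3}/S$ | $\beta^{-3}$ |
| The same coin with probability $q$, otherwise a blank | $(\beta^{-2}+\beta^{-3}/S)/q$ | $\beta^{-3}/q$ |
| $N(\beta,1)$ against $N(-\beta,1)$ | $\beta^{-2}+\beta^{-3}/S$ | $\beta^{-3}$ |
| $\nu(\lvert z\rvert\ge t)=(\beta/t)^a$ on $[\beta,1]$, for $2<a<3$ | $\beta^{-2}+\beta^{-a}/S^{a-2}$ | $\beta^{-a}$ |

*Table 1: Optimal orders, for $S$ as in Theorem 3.1. Constants in the last row depend on $a$.*

**Corollary 3.3 (Coin problem).** There is an absolute constant $C'$ such that, for large $n$ and $C'n^{-1/2}\le\beta\le n^{-1/3}/\log n$, the least width that attains advantage $2/3$ from $n$ flips is
$$\Theta\!\left(\frac1{n\beta^3}\right).$$
For $\beta=n^{-1/3}$, width $O(\log^{5/2}n)$ suffices.

**Corollary 3.4 (Majority).** For large odd $n$, the least width of a one-pass algorithm that computes majority on 99% of $\{\pm1\}^n$ is $\Theta(\sqrt n)$. The least size of a read-once program that does so is $\Theta(n^{3/2})$.

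The calculations behind the table and the corollaries are in Appendix A.

## 4 From Bounded Memory to Penalized Hinges

We define a potential that measures the information in the memory, and then bound how much one sample can add to it.

### 4.1 The Penalized Hinge Framework

For an observation $Y$, let $m_Y=\mathbb E[\sigma\mid Y]$. Among events $A$ determined by $Y$, the largest value of $\mathbb E[(\sigma-c)\mathbf 1_A]$ is the hinge value $\mathbb E(m_Y-c)_+$. We mix these problems uniformly over $c$ and charge each for the quantile at which it cuts.

A *forecast from $Y$* is a random variable $G\in[-1,1]$ computed from $Y$ and independent randomness. It encodes one event $A_c=\{G>c\}$ for each hinge.

**Definition 4.1 (Potential).** Fix $\varepsilon\in(0,1]$. Put
$$\Psi(G)=2\int_{-1}^1\Big(\mathbb E[(\sigma-c)\mathbf 1_{A_c}]-\varepsilon\Pr(A_c)\big(1-\Pr(A_c)\big)\Big)\,dc-1,$$
and let $\Phi(Y)$ be the supremum of $\Psi(G)$ over forecasts from $Y$.

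Let $G'$ be an independent copy of $G$. We have $2\int_{-1}^G(\sigma-c)\,dc=2\sigma G-G^2+2\sigma+1$, and $|G-G'|=\int|\mathbf 1\{G>c\}-\mathbf 1\{G'>c\}|\,dc$. Taking expectations gives the closed form
$$\Psi(G)=\mathbb E[2\sigma G-G^2]-\varepsilon\,\mathbb E|G-G'|.\tag{2}$$

**Lemma 4.2 (Basic properties).**

1. If $Y$ is constant, then $\Phi(Y)=0$.
2. If $Y'$ is computed from $Y$ and independent randomness, then $\Phi(Y')\le\Phi(Y)$.
3. If some test of $Y$ has advantage $\alpha=\varepsilon$, then $\Phi(Y)\ge\alpha^2/4$.

*Proof.* In part 1, every forecast has $\mathbb E[\sigma G]=0$, so $G=0$ is optimal in (2). In part 2, every forecast from $Y'$ is a forecast from $Y$. For part 3, let $O\in\{\pm1\}$ be the decision, so that $\mathbb E[\sigma O]=\alpha$ and $\mathbb E|O-O'|\le1$. The forecast $G=\alpha O/2$ has $\Psi(G)\ge\alpha^2-\alpha^2/4-\alpha^2/2$. ∎

The next lemma is the central estimate. The gain from refining an observation is accounted for within each bin, and each bin has a deductible proportional to its probability.

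**Lemma 4.3 (Bin-wise gain).** Let $Y$ take finitely many values, with $w_a=\Pr(Y=a)$. Let $Z$ be an observation that determines $Y$, and put $\Delta=m_Z-m_Y$. Then
$$\Phi(Z)-\Phi(Y)\le\mathbb E\big[(|\Delta|-\varepsilon w_Y/2)_+^2\big].$$

*Proof.* Let $G$ be a forecast from $Z$. Put $\bar G=\mathbb E[G\mid Y]$, which is a forecast from $Y$, and $D=G-\bar G$. Since $\mathbb E[D\mid Y]=0$ and $\mathbb E[\sigma D]=\mathbb E[m_ZD]$,
$$\mathbb E[2\sigma G-G^2]-\mathbb E[2\sigma\bar G-\bar G^2]=\mathbb E[2\Delta D-D^2].$$

For the penalty, take an independent copy $(Y',G')$ of $(Y,G)$ and condition on $Y=a$, $Y'=b$. If $a\ne b$, Jensen's inequality bounds the conditional mean of $|G-G'|$ below by $|\bar G(a)-\bar G(b)|$. If $a=b$, Jensen's inequality applied to $G'$ alone bounds it below by $\mathbb E[\,|D|\mid Y=a]$. The second case has probability $w_a^2$. Hence
$$\mathbb E|G-G'|\ge\mathbb E|\bar G-\bar G'|+\mathbb E\big[w_Y|D|\big].$$
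By (2),
$$\Psi(G)-\Psi(\bar G)\le\mathbb E\big[2\Delta D-D^2-\varepsilon w_Y|D|\big].$$
The integrand is at most $2(|\Delta|-\varepsilon w_Y/2)|D|-D^2$, which is at most $(|\Delta|-\varepsilon w_Y/2)_+^2$. Take the supremum over $G$. ∎

**Lemma 4.4 (One fresh sample).** In Lemma 4.3, suppose that on the event $\{Y=a\}$ the observation $Z$ consists of $a$ and one fresh sample. Then this event contributes at most $8w_aH(\varepsilon w_a/4)$ to the bound.

*Proof.* Let $m$ be the posterior mean given $Y=a$. If $|m|=1$, then $\Delta=0$. Otherwise the sample has conditional law $(1+mz)\,d\nu\le2\,d\nu$, and the new posterior mean is $(m+z)/(1+mz)$. Therefore
$$|\Delta|=\frac{|z|(1-m^2)}{1+mz}\le(1+|m|)|z|\le2|z|.$$
The contribution is at most $2w_a\,\mathbb E_\nu(2|z|-\varepsilon w_a/2)_+^2\le8w_aH(\varepsilon w_a/4)$. ∎

### 4.2 Proofs of the Lower Bounds

In both proofs take $\varepsilon=\alpha$. By Lemma 4.2, the potential must rise from $0$ to at least $\alpha^2/4$.

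*Proof of Theorem 3.1, part 1.* The definition of $\rho_S$ gives $H(t)\le\rho_S\,(1+1/(St))$. The state $Y_i$ is computed from $(Y_{i-1},X_i)$. By Lemmas 4.2–4.4, summing over the at most $S$ states of positive probability,
$$\Phi(Y_i)-\Phi(Y_{i-1})\le\sum_a8w_aH(\alpha w_a/4)\le8\rho_S\sum_a\Big(w_a+\frac4{\alpha S}\Big)\le\frac{40\rho_S}{\alpha}.$$
Hence $40n\rho_S/\alpha\ge\alpha^2/4$. ∎

*Proof of the lower bound in Theorem 3.2.* List the non-sink nodes in a topological order $v_1,\dots,v_s$. Let $Y_i$ be the first node on the computation path that is not among $v_1,\dots,v_i$. Then $Y_0$ is the source and $Y_s$ is a sink.

Let $Z_i$ consist of $Y_{i-1}$ and, if $Y_{i-1}=v_i$, the sample read at $v_i$. That sample is fresh because the program is read-once. The node $Y_i$ is computed from $Z_i$, and $\Delta=0$ outside the event $\{Y_{i-1}=v_i\}$. If this event has probability $w>0$, the potential rises by at most $8wH(\alpha w/4)\le32\omega/\alpha$. If $w=0$, it does not rise. Hence $32s\omega/\alpha\ge\alpha^2/4$. ∎

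## 5 From Quantile Schedules to Optimal Testers

We construct a schedule that lifts the curve $R_i$ a constant distance above the diagonal. Repetition then gives advantage $2/3$.

### 5.1 Key Steps and Technical Lemmas

The schedule works at several scales, which we collect in one definition.

**Definition 5.1 (Ladder).** A *ladder* consists of a function $f$ of one sample, numbers $t,\eta>0$, an integer $J\ge0$, and powers of two
$$D_0<\dots<D_J=\tfrac18,\qquad\delta_0\le\dots\le\delta_J,\qquad\delta_j\le D_j,$$
that satisfy the following conditions.

- **(L1)** We have $zf\ge f^2$, $g:=\mathbb E_\nu f^2>0$ and $\delta_0\le t/2$. Every nonzero value of $|f|$ lies in $[t,8D_0]$.
- **(L2)** For $j\ge1$, we have $r_j:=D_j/D_{j-1}\ge4$ and $\delta_j^2\le16\eta D_{j-1}^2$.
- **(L3)** The number $1/(64\eta)$ is an integer that is at least $J+1$.

Fix a ladder. The grids $\Gamma_j=\delta_j\mathbb Z$ satisfy $\Gamma_j\subseteq\Gamma_{j-1}$. A *position* at scale $j$ is a multiple $p$ of $D_j$ whose *window* $W_j(p)=[p-D_j,\,p+4D_j]$ lies in $(0,1)$. The endpoints of the window belong to $\Gamma_j$.

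We bound $R_i$ below by smooth functions. Call $\varphi:[0,1]\to\mathbb R$ *$\kappa$-regular* if $\varphi'(0)=1$ and $\varphi'$ is $\kappa$-Lipschitz. If $\kappa\le1/2$, then $\varphi'\ge1/2$. Moreover, if $R$ is concave and $R\ge\varphi$ at two points $u_1<u_2$, comparison with the chord gives
$$R(v)\ge\varphi(v)-\tfrac14(v-u_1)(u_2-v)\qquad\text{for }u_1\le v\le u_2.\tag{3}$$

**Step 1: One sample lifts a finely partitioned window.**

**Lemma 5.2.** Let $p$ be a position at scale $0$, let $\varphi$ be $\frac12$-regular, and suppose that $R_{i-1}\ge\varphi$ on $\Gamma_0\cap W_0(p)$. Then $R_i(u)\ge\varphi(u)+g/32$ for every $u\in U_i\cap\Gamma_0\cap[p,p+3D_0]$.

**Step 2: A large bump is a sum of small bumps.** Let $B=\chi*\chi*\chi$, where $\chi=\mathbf 1_{[0,1]}$. This quadratic spline is supported on $[0,3]$. It satisfies $0\le B\le1$, $B(1)=1/2$ and $\sum_{i\in\mathbb Z}B(x-i)=1$. Almost everywhere,
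$$B''(x)=\chi(x)-2\chi(x-1)+\chi(x-2).\tag{4}$$
Define the *bump*
$$b_{j,p}(u)=\eta D_j^2\,B\Big(\frac{u-p}{D_j}\Big).$$
It is supported on $[p,p+3D_j]$, and $|b_{j,p}''|\le2\eta$.

**Lemma 5.3.** Let $p$ be a position at scale $j\ge1$. There is a list of at most $r_j^3(1+4/r_j^2)$ positions $p'$ at scale $j-1$, with repetitions allowed, such that:

1. every $W_{j-1}(p')$ lies in $W_j(p)$;
2. on $[p,p+3D_j]$, the bumps $b_{j-1,p'}$ sum to $b_{j,p}+\eta D_{j-1}^2$;
3. the sum of the bumps in any initial part of the list has second derivative at most $16\eta$ in absolute value, almost everywhere.

The extra height in part 2 repays what is lost by interpolating from a coarse grid.

**Step 3: A recursive schedule adds one bump.** Put
$$\kappa_j=\tfrac14+16\eta(J-j),\qquad T_j=\Big\lceil\frac{32\eta D_0^2}{g}\Big\rceil\prod_{k=1}^jr_k^3\Big(1+\frac4{r_k^2}\Big),$$
$$M_j=\frac{5D_0}{\delta_0}+1+\sum_{k=1}^j\Big(\frac{5D_k}{\delta_{k-1}}+1\Big).$$
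By (L3), $\kappa_j+2\eta\le1/2$ for all $j$.

**Lemma 5.4.** For each position $p$ at scale $j$ there is a schedule $\Sigma_j(p)$ of length at most $T_j$. Each of its sets contains $\Gamma_j\cap W_j(p)$ and has at most $M_j$ elements. It has the following property, which persists if further thresholds are added to its sets.

If $\varphi$ is $\kappa_j$-regular and $R\ge\varphi$ on $\Gamma_j\cap W_j(p)$ when the schedule starts, then $R\ge\varphi+b_{j,p}$ on that set when it ends.

**Step 4: Repeating the largest bump gives constant advantage.**

**Lemma 5.5.** Every ladder yields a tester with at most $M_J+1$ states, at most $T_J/(8\eta)$ samples, and advantage at least $2^{-10}$.

### 5.2 Proofs of the Upper Bounds

We use two ladders. The first has a single scale and collects strong evidence. The second has many scales and collects weak evidence.

**Proposition 5.6 (Strong evidence).** Let $K\ge4$ be a power of two with $H(1/K)>0$. Advantage $2^{-10}$ is attainable with $O(K)$ states and $O(1/H(1/K))$ samples.

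*Proof.* Take $J=0$, $D_0=1/8$, $\eta=1/64$, $t=1/K$, $\delta_0=t/2$ and $f=z\mathbf 1\{|z|\ge t\}$. This is a ladder with $g=H(1/K)\le1$. It has $M_0=O(K)$ and $T_0=O(1/g)$. Apply Lemma 5.5. ∎

**Proposition 5.7 (Weak evidence).** Let $K$ and $\tau\le1/(2K)$ be powers of two with $\pi:=\nu(|z|\ge\tau)>0$. Define $\ell$ by $2^\ell=8/(K\tau)$, and suppose that $K\ge256\sqrt{\ell+1}$. Advantage $2^{-10}$ is attainable with $O(K+\ell^{5/2})$ states and $O(1/(K\tau^3\pi))$ samples.

*Proof.* Take
$$t=\tau,\quad f=\tau\,\mathrm{sign}(z)\mathbf 1\{|z|\ge\tau\},\quad\delta_0=\frac\tau2,\quad D_0=\frac{K\tau}{64},\quad\eta=\frac1{64(\ell+1)}.$$
Then $g=\tau^2\pi$ and $(1/8)/D_0=2^\ell\ge16$. Let $r$ be the power of two in $[4\sqrt{\ell+1},\,8\sqrt{\ell+1})$, so that $K\ge32r$. Factor $2^\ell=r_1\cdots r_J$, with $J\ge2$ and
$$r_1=4,\qquad r_2=\dots=r_{J-1}=r,\qquad4\le r_J<4r.$$
This defines the $D_j$. For $j\ge1$ put $\delta_j=D_{j-1}/r$.

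These choices form a ladder. We have $\delta_1/\delta_0=K/(32r)\ge1$. Condition (L1) holds because $8D_0\ge\tau$. Condition (L2) holds because $r^2\ge1/(4\eta)$. Condition (L3) holds because $J\le\ell$.

*States.* We have $D_1/\delta_0=K/8$. For $j\ge2$ we have $D_j/\delta_{j-1}=r_jr_{j-1}r\le4r^3$. Hence $M_J=O(K+\ell r^3)=O(K+\ell^{5/2})$.

*Samples.* The lower bound on $K$ gives $\eta D_0^2\ge\tau^2/16\ge g/16$. So $T_0\le64\eta D_0^2/g$. Also
$$\prod_{j=1}^J\Big(1+\frac4{r_j^2}\Big)\le\Big(\frac54\Big)^2e^{4\ell/r^2}\le3.$$
The number of samples in Lemma 5.5 is therefore at most
$$\frac1{8\eta}\cdot\frac{64\eta D_0^2}{g}\cdot3\Big(\frac1{8D_0}\Big)^3=O\Big(\frac1{D_0\,g}\Big)=O\Big(\frac1{K\tau^3\pi}\Big).\qquad∎$$

**Amplification.** Run a tester of advantage $2^{-10}$ on $2^{22}$ consecutive blocks of samples and count its acceptances. Compare their frequency with the midpoint of the two acceptance probabilities. By Hoeffding's inequality, each error probability is at most $e^{-2}<1/6$. The advantage is now at least $2/3$, and the numbers of states and samples have grown by constant factors.

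*Proof of Theorem 3.1, part 2.* Let $K\ge C_1\log^{5/2}(2/h)$ be a power of two, where $C_1$ is a large absolute constant. We attain advantage $2/3$ with $O(K)$ states and $O(1/\rho_K)$ samples. This suffices: choose $K\le S$ to be a small enough constant multiple of $S$, and use $\rho_K\ge(K/S)\rho_S$.

Let $A$ be the maximum of $\tau^3\nu(|z|\ge\tau)$ over powers of two $\tau\le1/(2K)$. For $t<1/K$, cover $[t,1/K)$ by the intervals $[\tau,2\tau)$ with $t/2<\tau\le1/(2K)$. This gives
$$H(t)\le H(1/K)+\sum_\tau\frac{4A}{\tau}\le H(1/K)+\frac{16A}{t}.$$
For $t\ge1/K$ we have $H(t)\le H(1/K)$. Therefore
$$\rho_K\le H(1/K)+16KA.$$

If $H(1/K)\ge\rho_K/2$, apply Proposition 5.6 and amplify.

Otherwise, some power of two $\tau\le1/(2K)$ satisfies $K\tau^3\nu(|z|\ge\tau)\ge\rho_K/32$. Since $H(\sqrt{h/2})\ge h/2$, we have $\rho_K\ge(h/2)^{3/2}$. Thus
$$(K\tau)^3\ge K\tau^3\ge\frac{(h/2)^{3/2}}{32},$$
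and the number $\ell$ in Proposition 5.7 is $O(\log(2/h))$. For large $C_1$, that proposition applies and uses $O(K)$ states and $O(1/\rho_K)$ samples. Amplify. ∎

*Proof of the upper bound in Theorem 3.2.* Choose $t$ with $tH(t)\ge\omega/2$, and let $K$ be the power of two in $[4/t,8/t)$. Then $H(1/K)\ge H(t)$. Proposition 5.6 and amplification give a program of size $O(K/H(t))=O(1/\omega)$. ∎

### 5.3 Proofs of the Technical Lemmas

*Proof of Lemma 5.2.* Put $\xi=(f-\mathbb E_Qf)/16$. Then $\mathbb E_Q\xi=0$, and $|\xi|\le D_0$ by (L1). So $u+\xi\in W_0(p)$.

Because $u$ is a grid point, $u+\xi$ is within $|\xi|$ of one endpoint of its grid cell and within $\delta_0$ of the other. By (3) and Taylor's theorem,
$$R_{i-1}(u+\xi)\ge\varphi(u)+\varphi'(u)\,\xi-\frac{\xi^2}4-\frac{\delta_0|\xi|}4.$$
Using $P+Q=2\nu$ and (L1), we have
$$\mathbb E_P\xi=\frac{\mathbb E_\nu[zf]}8\ge\frac g8,$$
$$\mathbb E_P\xi^2\le\frac{2(\mathbb E_Pf^2+\mathbb E_Qf^2)}{256}=\frac g{64},$$
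$$\mathbb E_P|\xi|\le\frac{\mathbb E_\nu|f|}8\le\frac g{8t}.$$
Now $\varphi'(u)\ge1/2$ and $\delta_0\le t/2$. So (1) gives
$$R_i(u)-\varphi(u)\ge\frac g{16}-\frac g{256}-\frac g{64}\ge\frac g{32}.\qquad∎$$

*Proof of Lemma 5.3.* Write $r=r_j$, and identify the position $p+iD_{j-1}$ with the integer $i$. The list has two parts. The first is $i=-2,-1,\dots,3r-1$. The second is $i=i_1+i_2+i_3$, for the triples $(i_1,i_2,i_3)\in\{0,\dots,r-1\}^3$ in lexicographic order. The length is $r^3+3r+2\le r^3(1+4/r^2)$.

**Part 1.** Every window lies in $[p-3D_{j-1},\,p+3D_j+3D_{j-1}]$. This interval lies in $W_j(p)$ because $r\ge4$.

**Part 2.** The translates of $B$ in the first part sum to $1$ on $[0,3r]$. These bumps therefore sum to $\eta D_{j-1}^2$ on $[p,p+3D_j]$. For the second part, convolve the identity $\chi(x/r)=\sum_{i=0}^{r-1}\chi(x-i)$ with itself to obtain
$$r^2B(x/r)=\sum_{i_1,i_2,i_3}B(x-i_1-i_2-i_3).$$
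These bumps therefore sum to $b_{j,p}$.

**Part 3.** Encode an initial part of the list by $c(y)=\sum_ic_iy^i$, where $c_i$ counts the occurrences of $i$. With $[a]=1+y+\dots+y^{a-1}$, it has the form
$$c(y)=y^{-2}[a_0]+[a_1][r]^2+y^{a_1}[a_2][r]+y^{a_1+a_2}[a_3]$$
for some nonnegative integers $a_0,\dots,a_3$. By (4), the second derivative of the sum of bumps is piecewise constant. Its values are $\eta$ times the coefficients of $(1-y)^2c(y)$. The four terms of this product are
$$y^{-2}(1-y)(1-y^{a_0}),\quad[a_1](1-y^r)^2,\quad y^{a_1}(1-y^{a_2})(1-y^r),\quad y^{a_1+a_2}(1-y)(1-y^{a_3}).$$
Each has coefficients of absolute value at most $4$. ∎

*Proof of Lemma 5.4.* We use induction on $j$. By Lemma 2.4, $R(u)$ does not decrease while $u$ is kept as a threshold.

**Base case.** Let $\Sigma_0(p)$ repeat the set $\Gamma_0\cap W_0(p)$ for $T_0$ steps. We claim that after $i$ steps $R\ge\varphi+(i/T_0)b_{0,p}$ on this set. Each of these functions is $\frac12$-regular. Consecutive ones differ by at most $\eta D_0^2/T_0\le g/32$, and they agree outside $[p,p+3D_0]$. Lemma 5.2 advances the claim inside that interval. Outside it, the claim persists because the thresholds are kept.

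**Inductive step.** Put $F=\Gamma_{j-1}\cap W_j(p)$. Let $\Sigma_j(p)$ run the schedules $\Sigma_{j-1}(p')$ in the order given by Lemma 5.3, with $F$ added to every set. The bounds on length and size follow, since $|F|=5D_j/\delta_{j-1}+1$. Also $F\supseteq\Gamma_j\cap W_j(p)$.

At the start, (3) and (L2) give
$$R\ge\varphi-\frac{\delta_j^2}{16}\ge\varphi-\eta D_{j-1}^2\qquad\text{on }W_j(p).$$
We maintain the invariant that $R\ge\psi$ on $F$, where
$$\psi=\varphi-\eta D_{j-1}^2+\sum_{\text{completed }p'}b_{j-1,p'}.$$
All bumps vanish near $0$. By part 3 of Lemma 5.3, $\psi$ is therefore regular with constant $\kappa_j+16\eta=\kappa_{j-1}$.

Consider the next position $p'$. By part 1 of Lemma 5.3, $\Gamma_{j-1}\cap W_{j-1}(p')\subseteq F$. The induction hypothesis gives $R\ge\psi+b_{j-1,p'}$ on this subset after $\Sigma_{j-1}(p')$ has run. On the rest of $F$ the new bump vanishes and the thresholds are kept. So the invariant is preserved.

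At the end, part 2 of Lemma 5.3 gives $R\ge\varphi+b_{j,p}$ on $F\cap[p,p+3D_j]$. At the remaining points of $\Gamma_j\cap W_j(p)$, the bump $b_{j,p}$ vanishes. There the initial bound $R\ge\varphi$ still holds, because these points were thresholds throughout. ∎

*Proof of Lemma 5.5.* The point $p=1/4$ is a position at scale $J$, with window $[1/8,3/4]$. Run $\Sigma_J(1/4)$ a total of $N=1/(8\eta)$ times, which is an integer by (L3).

Initially $R(u)\ge u$. For $i\le N$, the function $u+i\,b_{J,1/4}(u)$ is regular with constant $2\eta i\le1/4=\kappa_J$. So Lemma 5.4 applies to every run. At the threshold $3/8$ we finally obtain
$$R(3/8)\ge\frac38+N\eta\cdot\frac1{64}\cdot B(1)=\frac38+2^{-10}.$$
Accepting the bins below this threshold is a best test of level $3/8$, and it has the stated advantage. ∎

## A Missing Proofs

*Entries of Table 1.* In the first two rows, $|z|=\beta$ with probability $q$ and $z=0$ otherwise, where $q=1$ in the first row. So $\rho_S=q\beta^2\min\{1,S\beta\}$ and $\omega=q\beta^3$.

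In the third row, $z(x)=\tanh(\beta x)$. Then $h=O(\beta^2)$, $tH(t)\le\mathbb E_\nu|z|^3=O(\beta^3)$ and $H(\beta/2)=\Omega(\beta^2)$. These give the same orders as for the coin.

In the last row, for $\beta\le t\le1$,
$$H(t)=t^2\,\nu(|z|\ge t)+\int_t^12s\,\nu(|z|\ge s)\,ds=\Theta(\beta^at^{2-a}),$$
and $H(t)=H(\beta)$ for $t<\beta$. So $\rho_S=\Theta\big(\beta^2\min\{1,S\beta\}^{a-2}\big)$ and $\omega=\Theta(\beta^a)$. ∎

*Proof of Corollary 3.3.* Since $\rho_S\le S\beta^3$, part 1 of Theorem 3.1 gives $S=\Omega(1/(n\beta^3))$. Part 2 gives
$$n^*(S)\le C(\beta^{-2}+\beta^{-3}/S).$$
The right side is at most $n$ when $\beta^2\ge2C/n$ and $S\ge2C/(n\beta^3)$. In the stated range such an $S$ is at least $2C\log^3n$, so the hypothesis of part 2 holds for large $n$. For $\beta=n^{-1/3}$, apply the same bound with $S=\lceil C\log^{5/2}(2/\beta^2)\rceil$. ∎

*Proof of Corollary 3.4.* For the upper bounds, keep the running sum and stop once its absolute value reaches $10\sqrt n$. By Kolmogorov's inequality, this stop occurs on at most 1% of inputs. The width is $O(\sqrt n)$ and the size is $O(n^{3/2})$.

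For the lower bounds, take $\beta=n^{-1/2}$. Under either coin, the density of the input with respect to the uniform distribution has second moment $(1+\beta^2)^n\le e$. By Cauchy–Schwarz, the program disagrees with majority with probability at most $\sqrt{e/100}<0.165$ under each coin. By the central limit theorem, the advantage of majority tends to $\Pr(|N(0,1)|\le1)>0.68$. The program thus has advantage at least $1/3$ for large $n$. Theorem 3.2 gives size $\Omega(\beta^{-3})=\Omega(n^{3/2})$, and a one-pass algorithm therefore has width $\Omega(\sqrt n)$. ∎
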